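\documentclass[11pt]{article}
\usepackage[margin=.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\fr}[1]{\langle #1\rangle}
\newcommand{\Loop}[3]{\textbf{from }#1\textbf{ do }(#2)\textbf{ until }#3}

\title{The Hard-Ball Gas is Turing Universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a fixed finite number of identical elastic balls in an empty cubical box can carry out any computation. There are no mirrors, obstacles or forces: the program and its data are both part of the initial condition. In every dimension $d\ge2$ we find a gas for which it is undecidable, given rational initial positions and velocities, whether a specified ball is ever hit, and whether the motion is periodic. All collisions along the trajectories concerned are binary and non-grazing. More generally, every reversible Turing machine is simulated step by step by a hard-ball flow, with an encoder and a decoder of linear complexity. This answers a question of Cotler and Rezchikov. We also show that time-bounded prediction of a fixed gas is \textbf{PSPACE}-hard. The same results hold with periodic boundary conditions.
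\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and overview}

The gas of identical hard balls in a box is the basic mechanical model of statistical physics. Its equations of motion contain nothing adjustable beyond the number of balls and the size of the box. It is also the standard example of chaos, and it motivated the ergodic theory of billiards \cite{Sin70,Sim13}.

Collisions of balls have been associated with computation since Fredkin and Toffoli \cite{FT82} showed that they implement logic gates. Their billiard ball computer needs fixed mirrors to steer the balls, and each ball carries one bit, so a device of fixed size is a finite automaton. Moore \cite{Moo90} found that a system with finitely many degrees of freedom can be a universal computer, by storing an unbounded tape in the digits of its coordinates. In his work, and in the constructions that followed it \cite{RTY94,Tao17,CMPP21,MR25}, the machine is built into a potential, a metric or a wall designed for the purpose. This leaves open whether the gas itself is a computer.

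Cotler and Rezchikov \cite{CR24} made such questions precise. In their \emph{computational dynamical systems}, the maps that translate between machine configurations and physical states must have low complexity, so that the computation cannot be hidden in the translation. They showed that hyperbolicity and conservation of volume each obstruct a robust form of universality. Among their open problems they ask whether some interpretation of the states of a hard-ball gas in a box makes it a computer, and they raise the possibility of proving that none does.

We show that the answer is yes. A single gas, with a fixed number of balls, is a universal computer with unbounded memory.

\subsection{Our results}

Balls have unit mass and unit diameter, and the box is a cube of integer side length. A trajectory is \emph{regular} if it has no grazing or multiple collisions (Section~\ref{sec:prelim}). Along such a trajectory the laws of motion are unambiguous.

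\subsubsection{Undecidability and universality}

Let $\mathcal H\subset\{1,2,\dots\}$ be the halting set of a universal Turing machine.

\begin{theorem}\label{thm:undecidable}
Let $d\ge2$. There are a gas of $N$ balls in a $d$-dimensional cube, a rational state $X_0$ in which ball $1$ is at rest, a rational vector $V$ that affects only the positions of two other balls, and $r_0>0$, with the following properties.
\begin{enumerate}
\item For every rational $r\in(0,r_0)$, the trajectory of $X_0+rV$ is regular for all $t\ge0$.
\item There is a computable sequence of rationals $r_j\in(0,r_0)$ such that the following are equivalent: $j\in\mathcal H$; ball $1$ is eventually hit on the trajectory of $X_0+r_jV$; this trajectory is periodic.
\end{enumerate}
\end{theorem}

\noindent Thus no algorithm predicts whether a resting ball will ever move, even when the rest of the initial state is fixed and one rational number is the only input. Rationality matters here. In a chaotic system it is easy to write an entire computation into the digits of a computable initial condition, as pointed out in \cite{MR25}. The number $r_j$ has $O(j)$ bits and is found without running any machine.

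The gas also follows each individual step of a computation.

\begin{theorem}\label{thm:cds}
For every $d\ge2$ and every reversible Turing machine $\T$, there is a gas in a $d$-dimensional cube whose flow extends to a computational dynamical system for $\T$. The encoder and decoder run in linear time, and all encoded states have regular trajectories. The step from a configuration $s$ takes time $2^{O(|s|)}$. In particular, there is a Turing-universal hard-ball gas.
\end{theorem}

\begin{remark}
The simulation is not robust in the sense of \cite{CR24}: configurations are encoded by points and not by regions with interior. This cannot be avoided. The gas preserves a finite measure on each bounded range of energies, so the argument of \cite{CR24} for measure-preserving systems excludes robust universality. Any finite part of the computation does survive sufficiently small perturbations, because the trajectory is regular.
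\end{remark}

\subsubsection{Complexity of prediction}

\begin{theorem}\label{thm:pspace}
For every $d\ge2$ there is a fixed gas in a $d$-dimensional cube for which the following problem is $\mathbf{PSPACE}$-hard. Given a rational state whose trajectory is promised to be regular, and an integer $t$ in binary, decide whether ball $1$ is hit before time $t$.
\end{theorem}

\noindent All three theorems carry over to the flat torus (Remark~\ref{rem:torus}).

\subsubsection{Outline of the proof}

The difficulty is that balls disperse. If stored information changes the point of impact in a collision, it changes the outgoing directions too, and the error grows. We therefore store numbers as \emph{delays} of balls along fixed paths. Almost every collision we use is with a ball at rest, which is indifferent to when it is struck.

Three things are then needed. First, the balls must be steered, although the box has no mirrors. We build exact mirrors out of balls and the walls of the box, and these restore themselves after each use. Second, a branch must be taken according to which of two delays is larger. This must work however close they are, and it must not disturb them. We achieve it with a gadget in which one ball jumps over another at the right moment. Third, delays can only be compared and shifted by constants, and we must compute with these operations alone. We store a counter as an irrational rotation and test it for zero against a window that the program shrinks as the computation grows.

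Section~\ref{sec:programs} treats the third point and Section~\ref{sec:hardware} the first two. Section~\ref{sec:proofs} combines them.

\section{Related work}

\paragraph{The billiard ball model.} In the model of Fredkin and Toffoli \cite{FT82}, prediction is \textbf{PSPACE}-complete when the number of balls and mirrors grows with the input; see \cite{DHHL22}. Its lattice version is Turing universal on an unbounded lattice \cite{DL02}. The mirrors have long been regarded as a defect of the model. Margolus \cite{Mar02} replaces them by constant streams of particles in a soft-sphere variant, and Zhang \cite{Zha09} reduces their number. Our gas has no mirrors, and neither the box nor the number of balls depends on the input.

\paragraph{One particle in a designed environment.} Moore \cite{Moo90} and Reif, Tygar and Yoshida \cite{RTY94} obtain undecidability for a particle or ray in three dimensions. Adejoh, Jakoby, Mohanty and Schindelhauer \cite{AJMS25} treat a planar pinball machine with moving walls and one-way gates. The idea of storing data in an arrival time appears in their work. The closest result to ours is that of Miranda and Ramos \cite{MR25}, who construct a planar billiard table for each reversible Turing machine. They note that a hard-sphere gas is also a billiard. However, their tables are built from the machine and have walls with infinitely many oscillations, so their theorem does not apply to the table that a gas determines.

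\paragraph{Finitely many interacting bodies.} Doron-Arad and Mossel \cite{DM26} recently proved that predicting the Newtonian three-body problem is \textbf{PSPACE}-hard, with masses that depend on the instance. In Theorem~\ref{thm:pspace} the system is fixed and only the state and the time vary. Their number of bodies is of course far smaller than ours.

\paragraph{Reversible programming.} Our use of counters follows Bennett \cite{Ben73} and Morita \cite{Mor96}, and our loops are those of reversible flowchart languages \cite{YAG08}. The facts we use about rational approximations of $\sqrt2$ are classical.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hard balls}

The box is the cube of side $2L+1$ centered at the origin, so the centers of the balls range over $[-L,L]^d$. A state is the list of all positions and velocities. It is \emph{rational} if all its coordinates are. Balls move uniformly between collisions. A ball that meets a wall reverses the normal component of its velocity. Two balls that meet exchange the components of their velocities along the line of centers.

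A trajectory is \textbf{regular} if it has finitely many contacts in each bounded time interval, each contact has nonzero normal relative velocity, and no ball is in two contacts (with balls or walls) at once. We write $\varphi_t$ for the flow.

Balls whose centers and velocities lie in a coordinate plane stay in that plane. It therefore suffices to prove our theorems for $d=2$, which we assume from now on.

\subsection{Machines and simulation}

Our Turing machines have finitely many two-sided tapes over $\{0,\dots,B-1\}$, where $B\ge2$ and $0$ is the blank. In one step, a \textbf{reversible} machine applies a partial injection to the tuple consisting of its state and the scanned symbols. It then moves each head by at most one cell, as determined by the new state. We extend the partial injection to a permutation, so that $\T$ is a bijection of the set $S$ of configurations with finitely many non-blank cells.

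We regard each half-tape as a nonnegative integer in base $B$, with its least significant digit next to the head. The size $|s|$ of a configuration is one plus the total number of digits of these integers. The integer $0$ has no digits.

We use two theorems of Bennett. Every Turing machine has a reversible simulation that halts on the same inputs with the same outputs, runs forever on the others, and never re-enters its initial state $q_0$ \cite{Ben73}. If the original machine uses polynomial space, the simulation can be chosen to do so too \cite{Ben89}. (Bennett's rules take the form above once each is given an intermediate state of its own.) The input is written to the right of the first head, and all else is blank.

\begin{definition}[after \cite{CR24}]
A flow $\varphi_t$ on a subset of $\R^n$ extends to a \textbf{computational dynamical system} for $\T$ if there are an encoder $\mathcal E:S\to\R^n$, a partial decoder $\mathcal D:\R^n\rightharpoonup S$, and a computable slowdown $\tau>0$ on the domain of $\mathcal D$, such that
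\[
\mathcal D\circ\mathcal E=\mathrm{Id},\qquad \mathcal D\big(\varphi_{\tau(X)}(X)\big)=\T(\mathcal D(X))\quad\text{whenever $\mathcal D(X)$ is defined.}
\]
The maps $\mathcal E$ and $\mathcal D$ must be computed by Blum--Shub--Smale machines \cite{BSS89} with computable constants. They run in \textbf{linear time} if they take $O(|s|)$ steps on input $s$ and on output $s$, respectively.
\end{definition}

\section{Computing with comparisons}\label{sec:programs}

\subsection{Comparison programs}

The following model describes what the collisions will be able to do.

\begin{definition}
A \textbf{comparison program} has finitely many real registers, each labeled \emph{fast} or \emph{slow}. It is a finite list of instructions
\begin{equation}\label{eq:instruction}
\textbf{if } x-y>a\textbf{ then }(x,y)\leftarrow(x+b,\,y+c),
\end{equation}
where $x$ is fast, $y$ is slow, and $a,b,c\in\Q(\sqrt2)$. An execution of \eqref{eq:instruction} is \textbf{legal} if $x-y-a$ is nonzero and has the same sign before and after. A \textbf{round} executes the list once.
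\end{definition}

We call $x-y>a$ a \emph{comparison}, and $x-y=a$ a \emph{tie}. We keep one fast and one slow register equal to zero, so that any register can be compared with a constant.

\begin{lemma}\label{lem:add}
Let $C$ be a Boolean combination of comparisons that do not involve the register $z$. Let $c\in\Q(\sqrt2)$ and $M>0$. There is a list of instructions that adds $c$ to $z$ if $C$ holds and has no other effect. Its execution is legal and keeps the registers uniformly bounded, provided that $C$ involves no tie and the registers lie in $[-M,M]$ before and after.
\end{lemma}

\begin{proof}
First let $C$ be a single comparison $x-y>a$, let $z$ be slow, and take an integer $A>4M$. Use three instructions. If $x-y>a$, add $(A,A)$ to $(x,y)$. If $x-z>A/2$, add $(0,c)$ to $(x,z)$. If $x-y>a$, subtract $(A,A)$ from $(x,y)$. If $z$ is fast, replace $(A,A)$ by $(-A,-A)$, and in the middle add $(c,0)$ to $(z,y)$ if $z-y>A/2$.

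In general, let $C$ be built from comparisons $C_0,\dots,C_{m-1}$. Take an auxiliary register $u=0$, and add $2^i$ to it if $C_i$ holds. The amount to be added to $z$ is now a function $f(u)$. Put $f(-1)=0$. For each $j=0,\dots,2^m-1$, add $f(j)-f(j-1)$ to $z$ if $u>j-\frac12$. Finally undo the additions to $u$.
\end{proof}

\subsection{Reversible flowcharts}

Let $\fr{x}$ be the representative of $x$ modulo $1$ in $[-\frac12,\frac12)$. A \textbf{dial} is a register with values in $(\Z+\Q\sqrt2)\cap(-\frac12,\frac12)$. To \emph{rotate} a dial $x$ by $\alpha\in\Q\sqrt2$ is to replace it by $\fr{x+\alpha}$.

The \emph{data} of a flowchart consist of finitely many dials, finitely many variables with finite ranges, and possibly a fast read-only input register with value in $(0,\frac12)$. An \emph{operation} rotates a dial or permutes the joint values of the finite variables. A \emph{test} is a Boolean combination of conditions on the finite variables and comparisons $x>y$ between a fast and a slow data register.

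A \textbf{flowchart} is a finite directed graph in which each edge carries a test or an operation. Two edges with the same source, or with the same target, must carry mutually exclusive tests. A step follows the outgoing edge that is an operation or whose test holds.

\begin{lemma}\label{lem:compile}
For every flowchart there is a comparison program, one round of which performs one step. Its registers are the data registers, bits recording the current node and the finite variables, and auxiliary registers that vanish between rounds. The round is legal and keeps the registers uniformly bounded, provided that a step is possible and no fast data register equals a slow one before or after it.
\end{lemma}

\begin{proof}
Absorb the finite variables into the nodes. This preserves the exclusion property. Regard an operation as carrying the test `true'. Use a bit $u_q$ for each node $q$, equal to $1$ exactly at the current node, and an auxiliary bit $v_e$ for each edge $e$. Carry out the following five phases in order, each for all edges $e:q\to q'$, using Lemma~\ref{lem:add}.
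\begin{enumerate}
\item Add $1$ to $v_e$ if $u_q=1$ and the test of $e$ holds.
\item Subtract $1$ from $u_q$ if $v_e=1$.
\item Perform the rotation carried by $e$, if any, if $v_e=1$.
\item Add $1$ to $u_{q'}$ if $v_e=1$.
\item Subtract $1$ from $v_e$ if $u_{q'}=1$ and the test of $e$ holds.
\end{enumerate}
Exclusion at sources shows that phase 1 sets one bit. Exclusion at targets shows that phase 5 clears that bit and changes no other.

For phase 3, reduce the angle modulo $1$ to $\alpha\in[0,1)$ and use an auxiliary bit $v$. Add $1$ to $v$ if $v_e=1$ and $x>\frac12-\alpha$. Add $\alpha$ to $x$ if $v_e=1$. Subtract $1$ from $x$ if $v=1$. Subtract $1$ from $v$ if $v_e=1$ and $x<\alpha-\frac12$. There are no ties, since $\frac12\notin\Z+\Q\sqrt2$ and bits are compared with $\frac12$.
\end{proof}

A \emph{routine} is a flowchart with an entry node that has no incoming edge and an exit node that has no outgoing edge. Routines can be composed. Reversing all edges and inverting all operations gives the inverse routine $F^{-1}$, which retraces the runs of $F$. We can branch on a test, and merge again on the same test, if the branches do not change its truth value. Finally,
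\[
\Loop{A}{F}{C}
\]
denotes the routine with a central node and four test edges. An edge $A$ leads from the entry to the center, and an edge $C$ from the center to the exit. An edge $\neg C$ leads from the center to the entry of $F$, and an edge $\neg A$ from the exit of $F$ to the center. It repeats $F$ until $C$ holds, provided that $A$ holds at the start and fails after every pass.

\subsection{Counters and an exact zero test}

Fix an odd integer $Q>70B$. A \textbf{counter} with value $n\ge0$ consists of a fast dial $\fr{n\sqrt2/Q}$ and a finite variable $n\bmod QB$. It is incremented or decremented by two operations.

Put $\lambda=1+\sqrt2$ and define integers $p_j,q_j$ by $\lambda^j=p_j+q_j\sqrt2$. Then $p_j$ is odd, $p_j\le\lambda^j$, and $p_{j+2}=p_j+2p_{j+1}$. For $j\ge1$,
\[
\theta_j:=\frac{(-\lambda)^{-j}}{\sqrt2}=\frac{p_j}{\sqrt2}-q_j=\Big\langle\frac{p_j}{\sqrt2}\Big\rangle .
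\]
A \textbf{gauge at level} $k\ge0$ is a pair of slow dials $g^-=\theta_{2k+1}<0<g^+=\theta_{2k+2}$. We will rotate these dials only by $\pm\sqrt2$, so they stay in $\frac{\sqrt2}2+\Z[\sqrt2]$. Since $Q$ is odd, they never equal the dial of a counter.

\begin{lemma}\label{lem:zero}
Given a gauge at level $k$, and $0\le n\le\frac Q2\lambda^{2k}$, we have $n=0$ if and only if $Q\mid n$ and $g^-<\fr{n\sqrt2/Q}<g^+$.
\end{lemma}

\begin{proof}
Let $n=Qm$ with $1\le m\le\frac12\lambda^{2k}$, and let $m'$ be the integer nearest to $m\sqrt2$. Then
\[
|\fr{m\sqrt2}|=\frac{|2m^2-m'^2|}{m\sqrt2+m'}>\frac1{4m}\ge\frac{\lambda^{-2k}}2>|g^\pm|.\qedhere
\]
\end{proof}

Below, `$n=0$' means this test. We keep a scratch counter $t$, normally zero. For a routine $F$ that does not change $n$ or $t$, `\textbf{repeat} $n$ \textbf{times} $F$' stands for
\begin{align*}
&\Loop{t=0}{n\leftarrow n-1;\ t\leftarrow t+1;\ F}{n=0};\\
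&\Loop{n=0}{t\leftarrow t-1;\ n\leftarrow n+1}{t=0}.
\end{align*}

We keep two gauges $G,G'$ and two more counters $a,b$. The data are \emph{at level $k$} if both gauges are at level $k$ and $(a,b,t)=(p_{2k+1},p_{2k+2},0)$. Zero tests use $G$ unless we say otherwise.

\begin{lemma}\label{lem:refine}
There is a routine \textsc{Refine} that takes data at level $k$ to level $k+1$ in $2^{O(k+1)}$ steps and leaves the other data unchanged.
\end{lemma}

\begin{proof}
For a gauge $(g^-,g^+)$, consider the routine
\begin{align*}
&\textbf{repeat }b\textbf{ times }(a\leftarrow a+2;\ \text{rotate $g^-$ by }\sqrt2);\\
&\textbf{repeat }a\textbf{ times }(b\leftarrow b+2;\ \text{rotate $g^+$ by }\sqrt2).
\end{align*}
It takes $(a,b)$ to $(p_{2k+3},p_{2k+4})$ and preserves the relations $g^-=\fr{a/\sqrt2}$ and $g^+=\fr{b/\sqrt2}$. So it raises the gauge by one level.

Apply it to $G'$, using $G$ for the zero tests. From then on use $G'$ for the zero tests. Apply the inverse routine with the rotations omitted, which restores $(a,b)$. Then apply the routine to $G$. All counters tested are at most $p_{2k+4}<34\lambda^{2k}$, so Lemma~\ref{lem:zero} applies throughout.
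\end{proof}

Now let $\T$ be a reversible machine. We represent a configuration $s$ by holding the state and the scanned symbols in finite variables, and the half-tapes in counters. The data are at level $k=B(|s|-1)$.

\begin{proposition}\label{prop:step}
There is a routine \textsc{Step} that takes the representation of any configuration $s$ to that of $\T(s)$ in $2^{O(|s|)}$ steps.
\end{proposition}

\begin{proof}
For a half-tape $n$ and the scanned symbol $c$ on the same tape, define \textsc{Push}$(n)$ as follows. First multiply $n$ by $B$:
\begin{align*}
&\Loop{t=0}{n\leftarrow n-1;\ t\leftarrow t+1}{n=0};\\
&\Loop{n=0}{t\leftarrow t-1;\ n\leftarrow n+B}{t=0}.
\end{align*}
Next add $c$ to $n$, by branching on $c$. Then subtract $n$ from $c$ modulo $B$, which is a permutation of the finite variables. Finally, if $n\neq0$, apply $B$ copies of \textsc{Refine}.

This takes $(n,c)$ to $(Bn+c,0)$ and adjusts the level to the new number of digits. Initially $n<B^{|s|-1}\le\lambda^{2k}$. Hence $n$ and $t$ stay below $B\lambda^{2k}$ until the refinement begins, and all zero tests are correct.

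Every pair $(n',0)$ arises in this way from exactly one pair $(n,c)$. So the inverse routine removes the last digit of any half-tape and places it in $c$. To move a head to the right, apply \textsc{Push} to the left half-tape and its inverse to the right half-tape; a move to the left is symmetric. The routine \textsc{Step} applies the permutation that defines $\T$, and then moves the heads by branching on the new state.
\end{proof}

\section{Realizing comparison programs by collisions}\label{sec:hardware}

This section proves the following statement, which is the heart of the paper. Put $\varepsilon=10^{-7}$.

\begin{proposition}\label{prop:realize}
Consider a comparison program with $n$ registers and at least one instruction. Suppose that its constants lie in $2\Z[\sqrt2]$ and that its thresholds satisfy $|a|\le\varepsilon$. There are a planar gas of $N$ balls, a time $P\in\Q(\sqrt2)$ with $P>0$, and an injective affine map $\Psi:\R^n\to\R^{4N}$ with rational coefficients, with the following property.

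Suppose that a legal round takes $\mathbf x$ to $\mathbf x'$ and keeps all registers in $[-\varepsilon,\varepsilon]$. Then the trajectory of $\Psi(\mathbf x)$ is regular on $[0,P]$, and
\[
\varphi_P(\Psi(\mathbf x))=\Psi(\mathbf x').
\]
Moreover:
\begin{enumerate}
\item Each register affects only the positions of two balls.
\item For each instruction there is a ball, initially at rest, that is hit during $[0,P]$ if and only if the comparison in that instruction holds.
\item There is a ball whose motion is independent of $\mathbf x$ and has least period $P$.
\end{enumerate}
\end{proposition}

\subsection{Mirrors made of balls}

\paragraph{Tokens and cradle balls.} When a ball strikes a resting ball head-on, it stops and the other takes over its velocity, as in Newton's cradle. We call the traveling motion a \textbf{token}, whichever ball carries it. In such a collision the token jumps forward by one diameter, and the place where a ball rests moves back by one diameter. A later pass in the opposite direction restores both balls to their roles and the resting ball to its place. A resting ball used in this way is a \emph{cradle ball}.

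The velocity of a token will be $su$, where $u\in\Z^2$ is its \emph{direction} and the integer $s>0$ is its \emph{speed}. Lengths along its path are measured in units of $u$, so a jump has length $1/|u|$. Horizontal and vertical lines are called rows and columns.

\begin{lemma}[Buffers]\label{lem:buffer}
Let $X<L$ be an integer. Resting balls can be placed at rational points of a row, with abscissas in $(X,L)$, so that a ball moving to the right along the row returns exactly as if its center had been reflected at $X$. The resting balls end at their original places, and the motion is regular.
\end{lemma}

\begin{proof}
Put $m=L-X$ and place balls at $X+i-1+\frac i{m+1}$ for $1\le i\le m$. Consecutive centers are more than $1$ apart. The token makes $m$ unit jumps on its way to the wall and $m$ on its way back.
\end{proof}

We call this arrangement a \emph{buffer at $X$}. Buffers facing the other three walls are defined in the same way.

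Let $q\in\Z^2$, let $u\in\Z^2$ have both coordinates nonzero, and let $e$ be a coordinate unit vector with $u\cdot e>0$. Write $u=u_e+u_\perp$ with $u_e$ parallel to $e$ and $u_\perp$ perpendicular to it. A \textbf{reflector} with \emph{vertex} $q$ and \emph{normal} $e$ has a resting ball at $q+e$, called its \textbf{key}, and a buffer at $q+e+\frac\ell2u_e$. Here $\ell$ is a large even integer, the \emph{length} of the reflector. There are two kinds.
\begin{itemize}
\item A \textbf{retroreflector} has one more buffer, at $q+\frac\ell2u_\perp$.
\item A \textbf{mirror} has two more, at $q+\frac{\ell_1}2u_\perp$ and $q-\frac{\ell_2}2u_\perp$, where $\ell_1,\ell_2$ are large even integers with $\ell_1+\ell_2=\ell$.
\end{itemize}

\begin{lemma}[Reflectors]\label{lem:reflector}
A token that reaches $q$ with velocity $su$ leaves $q$ after time $\ell/s$. It leaves a retroreflector with velocity $-su$, and a mirror with velocity $s(u_\perp-u_e)$. All other balls are then back at rest in their places. In the meantime, motion occurs only on the row and the column through $q$.
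\end{lemma}

\begin{proof}
For $\sigma>0$ we have $|\sigma u+e|>1$, so the first contact with the key occurs when the token is at $q$. The key leaves with velocity $su_e$, and the incoming ball continues with velocity $su_\perp$. After time $\ell/s$ the key is back at $q+e$ with velocity $-su_e$. At the same time the other ball is back at $q$, with velocity $-su_\perp$ in a retroreflector and $su_\perp$ in a mirror. They do not touch in between. In their second collision the key hands over all its velocity.
\end{proof}

During this time we say that the reflector \emph{holds} the token. For timing purposes it acts as a path of length $\ell$, at every speed. While it holds a token its key is absent, so another token can cross its vertex. In a mirror, the ball moving perpendicular to $e$ crosses the vertex once, after time $\ell_1/s$.

\paragraph{Shuttles and switches.} A \textbf{shuttle} is a token that travels back and forth between two retroreflectors, along a segment through the key of some mirror. Its direction is $\pm u$, where $u=(1,1)$ or $u=(41,-1)$. Thus $|u|=\nu\sqrt2$ with $\nu=1$ or $\nu=29$. One pass displaces that key by one diameter and the next pass restores it. Suppose that the segment carries $m$ resting balls, including that key. Then the period of the shuttle is
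\begin{equation}\label{eq:shuttle}
\frac1s\Big(\Lambda-\frac{m\sqrt2}{\nu}\Big),
\end{equation}
where $\Lambda$ is twice the length of the segment plus the lengths of the two retroreflectors.

All tokens other than shuttles will have directions $(\pm7,\pm1)$. A \textbf{switch} is a mirror with normal $\pm(0,1)$, together with a shuttle of speed $1$ that displaces its key by $\pm(1,1)/\sqrt2$, with the same sign. The displaced key is more than $1.5$ away from both lines of slope $\pm\frac17$ through the vertex. So while the key is displaced, the switch is \emph{open} and tokens pass straight through.

\subsection{The comparator}

Put $w=(7,1)$ and $\rho=1/|w|=\sqrt2/10$. \emph{Fast} tokens have speed $101$ and \emph{slow} tokens have speed $99$.

A \textbf{comparator} is built along a line, which we parametrize as $\sigma w$. It has four mirrors with vertical normals, at
\[
A_s=-n_2w,\qquad A_f=-n_1w,\qquad O=0,\qquad A_+=n_3w,
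\]
where $n_1$, $n_2-n_1$ and $n_3$ are at least $1000$. The keys of $A_s$ and $A_f$ lie below their vertices, and the other two keys lie above. A slow token enters through $A_s$ and a fast token through $A_f$, and both are sent along the line towards $O$. The exits are $O$ and $A_+$.

The key of $O$ has its place at $k_0=(0,1)$. A shuttle of speed $1000$ and direction $\pm u$, with $u=(41,-1)$, displaces it to
\[
k_1=k_0+u/|u|=(0.9997\ldots,\ 0.9756\ldots)
\]
before the tokens arrive. We call this shuttle the \emph{shutter}. Its retroreflectors have vertical normals and lie at least $1000$ units of $u$ away on either side. Its other cradle balls lie far to the left.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.6]
\draw[->] (-2.6,-0.371)--(2.6,0.371) node[right]{$w$};
\draw[->,dashed] (-2.6,1.063)--(2.6,0.937) node[right]{$u$};
\draw[fill=gray!20] (0,1) circle (0.5); \node at (0,1) {$k_0$};
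\draw[fill=gray!20] (1.0,0.976) circle (0.5); \node at (1.0,0.976) {$k_1$};
\draw[fill=white] (0.42,0.06) circle (0.5); \node at (0.42,0.06) {front};
\draw[fill=white] (-0.581,-0.083) circle (0.5); \node at (-0.581,-0.083) {rear};
\end{tikzpicture}
\caption{The moment at which the shutter fires. The ball arriving from the left stops at $k_0$ and the ball at $k_1$ departs. In effect, a resting ball jumps over the front ball and lands in the path of the rear ball.}
\end{figure}

\begin{lemma}[Comparator]\label{lem:comparator}
Let $x\ne y$ with $|x|,|y|\le10^{-6}$. Suppose that the fast and slow tokens are released from $A_f$ and $A_s$ so as to follow
\[
\sigma_f(t)=101(t-x),\qquad \sigma_s(t)=\rho+99(t-y).
\]
Suppose that the shutter, moving to the right, strikes the ball at $k_1$ within $10^{-6}$ of the time $(0.06-\rho)/99$. We call $x$ and $y$ the delays of the tokens.

Then the token with the larger delay $\delta$ enters the mirror $O$ at time $\delta$. The other token, of speed $s$ and delay $\delta'$, continues to $A_+$ along $\rho+s(t-\delta')$. The two tokens collide once if $x<y$, and not at all if $x>y$. The motion is regular, from before the release of the three tokens until after their capture.
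\end{lemma}

\begin{proof}
We call the collision at $k_1$ the \emph{firing}. We go through the motion in order and check that there are no unintended contacts.

\emph{Release.} While the fast token is held we have $\sigma_f\le-1000$, and so $\sigma_s-\sigma_f>19$. Its two balls are at $(7\sigma_f,-n_1)$ and $(-7n_1,\sigma_f-1)$. The ball that carries the slow token, or is about to, has abscissa $7\sigma_s$ and height at least $\sigma_s$. It therefore misses both, and it crosses $A_f$ while the key of $A_f$ is absent. The key of $A_s$ stays far below the row of $A_f$ and far to the left of its column.

\emph{Before the firing.} The two tokens could first touch at time $t_*=(101x-99y)/2$. Since $|t_*|\le10^{-4}$, this is after the firing. At the firing the front ball has $0.059<\sigma<0.061$ and the rear ball has $-1<\sigma<0$. For $\sigma\le0.061$, the coordinates of $k_1-\sigma w$ exceed $0.5$ and $0.9$. So neither ball has touched the ball at $k_1$.

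Until the firing, the moving balls of the shutter stay in the quadrant of points with abscissa $\le0$ and height $\ge1$. Only a ball of height $\ge0$ can touch them, and this means the front ball when $\sigma\ge0$. Its abscissa is then nonnegative, so contact is possible only in the last $1/41000$ units of time before the firing. In that interval $\sigma>\frac1{25}$. The nearest point of the quadrant is $k_0$, and
\begin{equation}\label{eq:clear}
|\sigma w-k_0|^2=1+2\sigma(25\sigma-1)>1\qquad\text{for }\sigma>\tfrac1{25}.
\end{equation}

\emph{The departing shutter.} The firing leaves a ball at rest at $k_0$, which is now the key of $O$. From here on it stays on the vertical ray above $k_0$, and the shutter moves away from this ray. Let $r$ be the position of the shutter relative to the front ball at the firing. Then $r\in(0.5,1)\times(0.9,1)$, so $|r|>1$, $r\cdot u>19$ and $0<r\cdot w<8$. Hence $r\cdot(1000u-sw)>0$ for $s\le101$, and the shutter never touches the front ball. Its abscissa exceeds that of the rear ball by more than $1$, and it increases faster.

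\emph{The comparison.} We have $t_*-x=\frac{99}2(x-y)$ and $t_*-y=\frac{101}2(x-y)$. If $x>y$, the rear ball reaches $O$ at time $x<t_*$, and the front ball continues along $\sigma_s$. If $x<y$, the two balls collide head-on at time $t_*<y$ and exchange velocities. The rear ball then follows $99(t-y)$ and reaches $O$ at time $y$, while the front ball follows $\rho+101(t-x)$.

In both cases the front ball misses the key of $O$. This follows from \eqref{eq:clear} while $\sigma\le1$, and from its abscissa afterwards. When the rear ball strikes the key, the front ball is ahead of it by more than one diameter in the direction $w$. Let $s$ and $s'$ be the speeds of the front and rear balls at that moment. Afterwards their relative velocity satisfies
\[
\big(sw-s'(7,0)\big)\cdot w=50s-49s'\ge50\cdot99-49\cdot101>0,
\]
so they do not meet again.

\emph{Capture.} Once the front token is held by $A_+$, its two balls have both coordinates at least $1000$. The balls leaving $O$ are on the axes, and the shutter has height at most $1$. Once the shutter is held, its two balls have height below $-2$, while the other moving balls have height above $-1$.
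\end{proof}

The dynamics is reversible, and the time reversal of a reflector is a reflector. Reversing Lemma~\ref{lem:comparator} gives an \textbf{inverse comparator}. Its tokens enter through $O$ and $A_+$, and they leave through $A_f$ and $A_s$ according to their speeds. Time reversal changes the signs of the delays. So the token with the \emph{smaller} delay must enter through $O$, and the two tokens collide exactly when the fast one has the \emph{larger} delay. Here the shutter displaces the key as the tokens pass, and restores it later.

\subsection{Assembly}

\begin{proof}[Proof of Proposition~\ref{prop:realize}]
After each instruction insert a copy of it with $b=c=0$. This changes neither the effect of a round nor its legality. Each register will be the delay of one token, fast or slow according to its label.

\medskip\noindent\textbf{Step 1: Modules and routes.}
Give each register a \emph{home}. This is a retroreflector from which its token departs at the start of a round and to which it returns at the end. For a slow register, put one cradle ball in front of the home. Give each instruction a comparator followed by an inverse comparator, and number these $1,\dots,H$ in program order. Then $4\mid H$. Homes, comparators and inverse comparators are called \emph{modules}.

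We join the modules by \emph{routes}, each meant for a token of one speed and each changing its delay by a prescribed amount.
\begin{itemize}
\item For an instruction \eqref{eq:instruction}, four routes join the comparator to the inverse comparator. When the comparison holds, the fast token goes from $O$ to $A_+$ with its delay increased by $b$. The slow token goes from $A_+$ to $O$ with its delay increased by $c$. When it fails, the fast token goes from $A_+$ to $O$ and the slow token from $O$ to $A_+$, with delays unchanged.
\item For each register, routes lead from its home through the instructions that involve it, and back home. They change the delay of a fast token by differences of thresholds, so that it enters the comparator of \eqref{eq:instruction} with delay $x-a$ and comes home with delay $x$. They do not change the delay of a slow token.
\end{itemize}
Every prescribed change lies in $2\Z[\sqrt2]$. In a legal round, the token with the larger delay at a comparator also has the larger delay at the inverse comparator. It enters there through $A_+$, as required.

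Each entrance or exit of a module is a ray, which is used by at most two routes. Draw each route as a polygonal path with directions $(\pm7,\pm1)$ and a mirror at each turn. It leaves its initial ray and joins its final ray by mirrors with vertical normals. Where two routes share a ray, make the mirror nearer to the module a switch, to be opened for the other route.

Include one \emph{dead end} in each route. There the token passes an open switch and a number $m$ of cradle balls, meets a retroreflector, and comes back. It finds the switch closed and is turned aside. The cradle balls are restored, and the token has jumped forward by $2m\rho$.

\medskip\noindent\textbf{Step 2: Arithmetic of the delays.}
Let $R$ be a large integer, to be chosen in Step 4. We will choose rationals $0<t_0<t_1<\dots<t_{H+1}<1$, where $t_0$ and $t_{H+1}$ may depend on the register. We now choose integers $0=\kappa_0<\kappa_1<\dots<\kappa_{H+1}$. Put
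\[
T_h=Rt_h-\kappa_h\rho,\qquad P=R-\kappa_{H+1}\rho .
\]
For $1\le h\le H$, the time $T_h$ will play the role of $t=0$ in Lemma~\ref{lem:comparator} for module $h$. The times $T_0$ and $T_{H+1}$ belong to departure from home and return.

Measure the position of a token along its path from the vertex $O$, or from the home vertex, counting each reflector by its length. A token of speed $s$ and delay $\delta$ enters or leaves a module with position $\beta\rho+s(t-T_h-\delta)$. By Lemma~\ref{lem:comparator} and its reversal, the integer $\beta$ is as follows. The last row accounts for the cradle ball in front of a slow home.
\[
\begin{array}{l|l|l}
&\text{entering}&\text{leaving}\\\hline
\text{comparator}&\text{fast }0,\ \text{slow }+1&\text{by }O:0,\ \text{by }A_+:+1\\
\text{inverse comparator}&\text{by }O:0,\ \text{by }A_+:-1&\text{fast }0,\ \text{slow }-1\\
\text{home}&\text{fast }0,\ \text{slow }-1&\text{fast }0,\ \text{slow }+1
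\end{array}
\]
Consider a route from $h$ to $h'$ with values $\beta,\beta'$ at its ends. Let $\Lambda$ be the total length of its segments and reflectors. Equating the two expressions for the position of the token shows that the route changes the delay by $\gamma$, where
\begin{equation}\label{eq:route}
s\gamma=\Lambda-sR(t_{h'}-t_h)+\big(s(\kappa_{h'}-\kappa_h)+\beta'-\beta-2m\big)\rho .
\end{equation}
For the prescribed $\gamma\in2\Z[\sqrt2]$ we can write $s\gamma=2i+20j\rho$ with $i,j\in\Z$.

Choose $\kappa_h$ even for $h\equiv0,1$ and odd for $h\equiv2,3\pmod4$, with $10\mid\kappa_{H+1}$. On a route from a comparator to an inverse comparator, both $\kappa_{h'}-\kappa_h$ and $\beta'-\beta$ are odd. On every other route both are even, because each instruction is followed by its copy. Since $s$ is odd,
\[
m=\tfrac12\big(s(\kappa_{h'}-\kappa_h)+\beta'-\beta\big)-10j
\]
is an integer. It is positive if the $\kappa_h$ increase fast enough. Use this number of cradle balls. Then \eqref{eq:route} reduces to
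\begin{equation}\label{eq:length}
\Lambda=sR(t_{h'}-t_h)+2i .
\end{equation}
Give each shuttle $m=\nu s\kappa_{H+1}/10$ resting balls. By \eqref{eq:shuttle}, its period is $P$ provided that its $\Lambda$ equals $sR$.

\medskip\noindent\textbf{Step 3: Layout.}
Call the vertices of the reflectors and the places of the cradle balls \emph{sites}. For the moment, draw the line of each shuttle through the vertex of its mirror. We want two properties:
\begin{enumerate}
\item[(a)] no two sites lie on a common row or column;
\item[(b)] no site lies on the line of a segment unless it was put on that line by design.
\end{enumerate}
The lines of slope $\pm\frac17$ can be translated independently. Each site either slides freely along one line or is the intersection of two lines of slope $\pm\frac17$. Different sites of the second kind come from different pairs of lines. So (a) and (b) fail only on finitely many proper affine subspaces of the space of drawings. Choose a drawing with rational sites outside these subspaces.

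Dilate it by a large and sufficiently divisible integer. The sites on lines of slope $\pm\frac17$ then lie in the lattice generated by $(14,\pm2)$, so the segments between them have even lengths. The sites of a shuttle differ from the vertex of its mirror by integer multiples of $u$. All the distances that are nonzero by (a) and (b) exceed $10^5$. Now translate the line of each shuttle, with its sites, by one unit so that it passes through the key.

Let $W$ be a square containing all sites with a wide margin. Nothing chosen so far depends on $R$.

\medskip\noindent\textbf{Step 4: Schedule.}
Balls will move inside $W$ only during \emph{events}, which are of three kinds:
\begin{itemize}
\item the motion of Lemma~\ref{lem:comparator}, or its reversal;
\item any other trip of a token or shuttle from one reflector to the next, including its release and capture;
\item the crossing of a vertex by the sideways ball of a mirror.
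\end{itemize}
We assign a distinct rational \emph{date} in $(0,1)$ to every event, whether or not its route is used in a given round.

Choose the dates $t_h$ first. The mirrors $O$ and $A_+$ of a module serve tokens of both speeds. Give each of them $\ell_1=R\mu_1$ and $\ell=R\mu$, for small generic rationals $0<\mu_1<\mu$. This fixes the dates $t_h+\mu_1/s$ and $t_h+\mu/s$ for $s=99$ and $s=101$. For an inverse comparator use the reversed arrangement, with dates before $t_h$. Every other reflector belongs to a single route, shuttle or home. So the remaining events on each route can be given arbitrary increasing dates between those fixed at its ends.

On a shared ray, let the switch hold its token so briefly that the other token's passage falls outside the holding interval. In a dead end, the passage precedes the holding interval anyway. Give the shuttle of each switch two dates, immediately before and after the passage for which it must be open. Give each shutter its other date immediately before $t_h$, or immediately after in an inverse comparator. Thus no key is displaced while its mirror holds a token, except as described in Lemma~\ref{lem:comparator}.

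At date $0$ every token and shuttle is held by a retroreflector. Choose the dates so that $0$ is not the midpoint of any such holding interval, taken modulo $1$.

Now take $R$ large and sufficiently divisible. Give each reflector the length $sR$ times the duration of its holding interval, and define $\ell_1$ in the same way. These are even integers. In particular, a home has length $sR(1-t_{H+1}+t_0)$. A token that comes home at time $T_{H+1}+\delta$ therefore departs at time $P+T_0+\delta$.

On each route, change the length of the retroreflector in the dead end by a bounded even integer so that \eqref{eq:length} holds. On each shuttle, change the length of one retroreflector so that $\Lambda=sR$. Start each shuttle at a rational phase consistent with its dates. For the shutters, choose it so that the firing is within the tolerance of Lemma~\ref{lem:comparator}.

Every event now occurs within a bounded time of $R$ times its date, with a bound independent of $R$. For large $R$ the events are disjoint in time and all buffers lie far outside $W$. Finally, take $L$ larger than all buffer coordinates and install the buffers.

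\medskip\noindent\textbf{Step 5: Verification.}
Let $\Psi(\mathbf x)$ be the following state at time $0$. All resting balls are in their places and the shuttles have their chosen phases. The token of register $x_i$ has been held at home since time $-R(1-t_{H+1})+x_i$. The two balls of every held token are in free flight on a row and a column, away from their buffers. Their velocities are integer vectors, and their positions are rational affine functions of the time of capture. So $\Psi$ is injective, affine and rational, and property 1 holds.

Outside $W$, all balls lie on rows and columns that are far apart and cross only well inside $W$. So the only collisions there are those of Lemma~\ref{lem:buffer}. Inside $W$, every resting ball stays within distance $3$ of its site. By (a) and (b), a moving ball can meet only the resting balls designed for its line. Two moving balls are inside $W$ together only as described in Lemmas~\ref{lem:reflector} and~\ref{lem:comparator}.

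All delays at the modules are at most $2\varepsilon$ in absolute value, and legality excludes ties. By induction over the events, the trajectory is regular and the delays evolve as the program prescribes.

At time $P$ each shuttle has completed one period, and all resting places are occupied as at time $0$. It remains to check which ball is where. Reflectors, buffers and pairs of cradle passes do not permute the balls. Each instruction contains exactly one collision of its two tokens. It occurs in the comparator if the comparison fails, and in the inverse comparator if it holds. This exchanges the balls that carry them, and the inserted copy exchanges them back. Hence $\varphi_P(\Psi(\mathbf x))=\Psi(\mathbf x')$.

For property 2, take the key of the retroreflector in the dead end of a route that is used exactly when the comparison holds. For property 3, take the key of a retroreflector of any shuttle.
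\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

Consider a comparison program, and a family of legal runs whose registers are uniformly bounded. Multiply all constants and register values by
\[
\eta=D\lambda^{-m},
\]
where $D$ is an even positive integer that takes all the constants into $2\Z[\sqrt2]$. Since $\lambda$ is a unit of $\Z[\sqrt2]$, the new constants lie in $2\Z[\sqrt2]$ for every $m$. For large $m$ we have $\eta<1$, and all thresholds and register values are at most $\varepsilon/2$ in absolute value. Proposition~\ref{prop:realize} then applies to every round of these runs.

We can also make a ball report when a flowchart visits a given set of nodes. At the end of the round, use Lemma~\ref{lem:add} to record in an auxiliary bit whether the current node is in the set. Compare this bit with $\frac12$ in an instruction with $b=c=0$, and then clear it. The ball attached to this instruction by property 2 will be ball $1$.

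\begin{proof}[Proof of Theorem~\ref{thm:cds}]
Identify the exit of \textsc{Step} with its entry, and apply Lemma~\ref{lem:compile}. Let $\mathbf x(s)$ be the register vector that represents $s$ at this node. There are no ties, since a counter dial never equals a gauge dial. Put $\mathcal E(s)=\Psi(\eta\,\mathbf x(s))$, and let $\mathcal D$ be its inverse on $\mathcal E(S)$. Let $\tau(\mathcal E(s))$ be $P$ times the number of steps that \textsc{Step} takes on $s$.

By Propositions~\ref{prop:step} and~\ref{prop:realize}, the trajectory of $\mathcal E(s)$ is regular and reaches $\mathcal E(\T(s))$ at time $\tau=2^{O(|s|)}$. Appendix~\ref{app:coding} shows that $\mathcal E$ and $\mathcal D$ run in linear time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
Take a reversible machine $\T$ that, on input $1^j$, halts in a state $q_{\rm halt}$ if $j\in\mathcal H$ and otherwise runs forever. Let $z\in(0,\frac12)$ be the input register, let $c$ be the scanned symbol of the first tape, and let $n$ be its right half. Start from the blank configuration in state $q_0$, at level $0$. Let $F$ be the routine
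\begin{align*}
&\Loop{n=0}{\text{exchange the values $0$ and $1$ of }c;\ \textsc{Push}(n)}{z>g^+};\\
&\Loop{\text{state}=q_0}{\textsc{Step}}{\text{state}=q_{\rm halt}},
\end{align*}
where $g^+$ belongs to $G$. After $j$ passes of the first loop, the tape holds $1^j$ and $g^+=\theta_{2Bj+2}$. So this loop always ends. For $j\ge1$, it ends with $1^j$ when $z$ lies in the open interval
\[
I_j=\big(\theta_{2Bj+2},\ \theta_{2B(j-1)+2}\big).
\]
Compose $F$ with $F^{-1}$ and identify the final exit with the first entry. This flowchart runs forever. For $z\in I_j$, it reaches the exit of $F$ if and only if $j\in\mathcal H$. It returns to its initial node and data if and only if $j\in\mathcal H$.

Compile it by Lemma~\ref{lem:compile}, and let ball $1$ report visits to the exit of $F$. Subtract from each register other than $z$ its initial value, which lies in $\Q(\sqrt2)$. This changes only the thresholds of the program. Now rescale by $\eta$. All registers start at zero except the input, which starts at $r=\eta z$. The initial state of the gas is therefore $X_0+rV$, with $X_0$ and $V$ as in the statement. Put $r_0=\eta/2$.

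A tie could occur only if $z$ were equal to a gauge dial, and hence lay in $\frac{\sqrt2}2+\Z[\sqrt2]$. Since $D$ is even, this would give $r\in\Z[\sqrt2]$. No rational number in $(0,1)$ lies in this ring. This proves part 1.

Let $r_j$ be a rational in $\eta I_j$. One with $O(j)$ bits is easily computed. Ball $1$ is hit if and only if $j\in\mathcal H$, and in that case the trajectory is periodic. Conversely, suppose that the trajectory is periodic. By property 3 its period is a multiple of $P$. Since $\Psi$ is injective, the flowchart returns to its initial node and data, so $j\in\mathcal H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pspace}]
Let $\T$ be a reversible machine that decides a \textbf{PSPACE}-complete language in polynomial space. Let $F$ repeat \textsc{Step} from the state $q_0$ until a halting state is reached. Close up $F$ with $F^{-1}$ as above, and let ball $1$ report visits to the exit of $F$ in the accepting state. On an input of length $n$ the run is periodic. Its period is $2^{\mathrm{poly}(n)}$ rounds and its level is at most $\mathrm{poly}(n)$.

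Before rescaling, every quantity $x-y-a$ that occurs in this run is a nonzero element of $D_1^{-1}\Z[\sqrt2]$, for a fixed integer $D_1$. Its Galois conjugate is at most $2^{\mathrm{poly}(n)}$ in absolute value. Taking the norm gives $|x-y-a|\ge2^{-\mathrm{poly}(n)}$.

The instructions act by translations. So a perturbation of the initial registers that is smaller than half this margin never grows, and it changes no comparison and no legality condition. We may therefore replace the rescaled initial registers by rational approximations with $\mathrm{poly}(n)$ bits, computed in polynomial time. Applying $\Psi$ gives a rational state with a regular trajectory. If $\T$ accepts, ball $1$ is hit before time $2^{\mathrm{poly}(n)}$. Otherwise it is never hit.
\end{proof}

\begin{remark}[Periodic boundary conditions]\label{rem:torus}
Reflect a planar configuration in the walls of the box. This gives $4N$ balls on a flat torus of side $2(2L+1)$, and each collision with a wall becomes a collision of a ball with its mirror image. Regular trajectories go to regular trajectories. So Theorems~\ref{thm:undecidable}, \ref{thm:cds} and~\ref{thm:pspace} also hold on cubical flat tori of every dimension $d\ge2$. The vector $V$ then affects eight balls.
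\end{remark}

\section{Open Problems}

\paragraph{Speed.} Our counters change by one at a time, which causes the exponential slowdown. A faster simulation seems to need collisions that act on the delays by more than translations.

\begin{problem}
Can a fixed hard-ball gas simulate a universal Turing machine with polynomial slowdown?
\end{problem}

\paragraph{The number of balls.} Our $N$ is very large and we have not estimated it. Most of the balls sit in buffers, and the side of the box is chosen to suit the construction.

\begin{problem}
What is the least number of balls for which the problem of Theorem~\ref{thm:undecidable} is undecidable? Is it undecidable for two discs on a torus, which is essentially the Sinai billiard?
\end{problem}

\paragraph{Chaotic orbits.} The gas computes along special trajectories on which perturbations of the delays neither grow nor decay. An Anosov system has no such neutral directions. Our method therefore says nothing about the problems of \cite{CR24} on the complexity of Anosov diffeomorphisms.

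\begin{problem}
Can a hard-ball gas simulate a universal machine, from rational initial states, along trajectories that stay uniformly away from grazing and multiple collisions?
\end{problem}

\appendix
\section{The encoder and decoder run in linear time}\label{app:coding}

The only irrational constant needed is $\sqrt2$. The map $\Psi$, its inverse on its image, and multiplication by $\eta$ each take $O(1)$ steps.

\paragraph{Encoding.} Put $\alpha=\sqrt2/Q$. The dial of a half-tape is computed digit by digit from
\[
\fr{(Bn+c)\alpha}=\fr{B\fr{n\alpha}+c\alpha}.
\]
Each reduction modulo $1$ is applied to a bounded number and takes $O(1)$ steps. The gauges need $O(k+1)$ multiplications. The dials of $a$ and $b$ are obtained by running the recurrence for $p_j$ modulo $1$. The residues modulo $QB$ are computed alongside. Since $k=B(|s|-1)$, the total is $O(|s|)$.

\paragraph{Decoding.} The bits of the program give the finite variables. It remains to recover each half-tape $n$ from its dial in $O(\log(n+2))$ steps. Put $z_0=Q\fr{n\alpha}\in\Z[\sqrt2]$, and write $\bar z$ for the Galois conjugate of $z$. Then
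\[
|z_0|\le Q/2,\qquad |\bar z_0|=O(n+1),\qquad n=\frac{z_0-\bar z_0}{2\sqrt2}.
\]
Compute $z_{i+1}=\lambda z_i-d_i$, where $d_i$ is the integer nearest to $\lambda z_i$, and store the $d_i$. For $i\ge1$ we have $|z_i|\le\frac12$ and $|d_i|\le1$. The conjugates satisfy
\[
\bar z_{i+1}=-\lambda^{-1}\bar z_i-d_i .
\]
So after $O(\log(n+2))$ steps, $z_i$ belongs to the finite set $\{z\in\Z[\sqrt2]:|z|\le\frac12,\ |\bar z|\le2\}$. The machine detects this by equality tests and looks up $\bar z_i$. It then runs the conjugate recurrence backwards to find $\bar z_0$, and hence $n$. The base-$B$ digits of $n$ are extracted in $O(\log(n+2))$ further steps.

Finally, the machine encodes the configuration it has found and accepts only if the result equals its input. Thus $\mathcal D$ is defined exactly on $\mathcal E(S)$, and it takes $O(|s|)$ steps on $\mathcal E(s)$.

\end{document}
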